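\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand\R{\mathbf R}
\newcommand\Z{\mathbf Z}
\newcommand\Q{\mathbf Q}
\newcommand\Hy{\mathbf H}
\newcommand\PP{\mathbf P^1}
\newcommand\vis{\operatorname{vis}}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cK{\mathcal K}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\cT{\mathcal T}
\newcommand\cW{\mathcal W}
\newcommand\cY{\mathcal Y}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Lipschitz rigidity for $PSL_2(\Z[\frac1p])$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Lipschitz map from $PSL_2(\Z[\frac1p])$ to itself either lies at bounded distance from a commensurator, or has fibers which attain the full exponential growth rate of the group. In particular, every injective Lipschitz self-map is a quasi-isometry. The same holds for $PSL_2$ over the $S$-integers, $|S|\ge2$, of any number field with a real place. We also determine all pairs $m,n$ for which $PSL_2(\Z[\frac1m])$ admits a Lipschitz map with bounded fibers to $PSL_2(\Z[\frac1n])$.
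\end{abstract}

\section{Introduction}

Nonuniform lattices of higher rank have very few quasi-isometries. J. Taback \cite{T} showed that each quasi-isometry of $PSL_2(\Z[\frac1p])$ lies at bounded distance from a commensurator, and that the quasi-isometry type of this group determines $p$. Theorems of this kind are due to B. Farb and R. Schwartz \cite{FS,S} for Hilbert modular groups, and to A. Eskin \cite{E} for nonuniform lattices in Lie groups without rank one factors. K. Wortman \cite{W} completed the picture for $S$-arithmetic groups over number fields, including $PSL_2(\Z[\frac1m])$. Coarse surjectivity can often be dropped: see the work of D. Fisher and T. Nguyen \cite{FN,N} on quasi-isometric embeddings in equal rank.

These results start from an upper and a lower bound on distances. Here we discard the lower bound. The maps we consider need not be proper, and their fibers may grow at any exponential rate below that of the group. The ambient space $\Hy^2\times T_p$ has many such maps, since one can fold either factor. We show that for the lattice they are all commensurators.

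\subsection{Statement of results}

Let $F$ be a number field, let $S$ be a finite set of places containing the archimedean ones, and let $\Gamma=PSL_2(\mathcal O_{F,S})=SL_2(\mathcal O_{F,S})/\{\pm1\}$. This group acts on a product $X$ of $|S|$ hyperbolic spaces and trees, with basepoint $o$. We put $d(\gamma_0,\gamma)=d(\gamma_0o,\gamma o)$, where the metric on $X$ is normalized as in \S\ref{sec:rankone}. A ball $B(\gamma,r)$ in $\Gamma$ then has $e^{r+o(r)}$ elements. When $|S|\ge2$, this distance is quasi-isometric to a word metric \cite{LMR}.

For $\Gamma_m=PSL_2(\Z[\frac1m])$ we have $d(1,\gamma)=2\log\|A\|+O(1)$, where $A$ is a primitive integer matrix proportional to $\gamma$.

\medskip\noindent
{\bf Definition.} A map $f$ defined on $\Gamma$ is {\em thin} if there are $C$ and $\alpha<1$ such that
$$|f^{-1}(y)\cap B(\gamma,r)|\le Ce^{\alpha r}\qquad\text{for all }y,\ \gamma,\ r.$$

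A map between groups is called Lipschitz if it is Lipschitz for word metrics. It is {\em regular} \cite{BST} if, in addition, its fibers have bounded cardinality. Quasi-isometric embeddings, coarse embeddings and injective Lipschitz maps are regular, and regular maps are thin with $\alpha=0$.

Primed symbols refer to a second pair $(F',S')$. A {\em commensurator} is an isometry $c:X\to X'$ given by a field isomorphism $F\to F'$ carrying $S$ to $S'$, followed by an element of $PGL_2(F')$. The distance from $f:\Gamma\to\Gamma'$ to $c$ is $\sup_\gamma d(f(\gamma)o',c(\gamma o))$.

\medskip\noindent
{\bf Theorem A (Main Theorem).}
{\it Suppose that $|S|\ge2$, that $|S'|\le|S|$, and that $F'$ has a real place. Then every thin Lipschitz map $f:\Gamma\to\Gamma'$ lies at bounded distance from a commensurator. In particular $(F,S)\cong(F',S')$, and $f$ is a quasi-isometry. The distance and the quasi-isometry constants are bounded in terms of the two groups, the Lipschitz constant, $C$ and $\alpha$.}
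\medskip

Theorem A applies to self-maps of $PSL_2(\Z[\frac1p])$, of $\Gamma_m$ for every $m>1$, and of every Hilbert modular group. Its proof does not use the known results on quasi-isometries of these groups.

The range $\alpha<1$ is optimal. Project $\Gamma_p$ to the tree $T_p$, and then map $T_p$ to a free subgroup of $\Gamma_p$ by a quasi-isometry. The result is Lipschitz, and each fiber is a union of boundedly many cosets of $PSL_2(\Z)$. So this map satisfies the displayed inequality with $\alpha=1$, and it is not a quasi-isometry.

The condition $|S'|\le|S|$ is also optimal.

\medskip\noindent
{\bf Theorem B (Classification).}
{\it For integers $m,n>1$ the following are equivalent.
\begin{enumerate}
\item There is a thin Lipschitz map $\Gamma_m\to\Gamma_n$.
\item There is a quasi-isometric embedding $\Gamma_m\to\Gamma_n$.
\item Either $m$ and $n$ have the same prime divisors, or $n$ has more prime divisors than $m$.
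\end{enumerate}}

Some condition on $F'$ is needed. If $F$ is real quadratic and $F'=F(i)$, the inclusion $PSL_2(\mathcal O_F)\subset PSL_2(\mathcal O_{F'})$ has $|S|=|S'|=2$ and infinite index. We do not treat totally complex target fields here.

Finally, one-sided estimates suffice to recognize $\Gamma_p$ among finitely generated groups.

\medskip\noindent
{\bf Theorem C (Lipschitz characterization).}
{\it Let $p$ be prime and let $\Lambda$ be a finitely generated group. Suppose there are a thin Lipschitz map $\Gamma_p\to\Lambda$ and a regular map $\Lambda\to\Gamma_p$. Then the quotient of $\Lambda$ by a finite normal subgroup is abstractly commensurable to $\Gamma_p$.}

\subsection{An outline of the proof of Theorem A}

{\bf Step 1 (The geometric model).} The group $\Gamma$ acts cocompactly on the complement $\Omega$ of a family of disjoint horoballs in $X$. A random point of $X$ is unlikely to be far from $\Omega$.

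\medskip\noindent
{\bf Step 2 (The Splitting Theorem).} On a product of sparse random trees in $X$, thinness yields a linear lower bound on distances, up to a sublinear error. Together with a theorem of B. Bowditch, this shows that $f$ is close to a product of thin maps of the factors.

\medskip\noindent
{\bf Step 3 (The Twisting Lemma).} We put an invariant measure on a space of limits of $f$. An entropy argument then produces a measure which relates the two lattices and is invariant under a unipotent element. The mechanism is that of A. Katok and R. Spatzier \cite{KS}.

\medskip\noindent
{\bf Step 4 (Action Rigidity).} Theorems of M. Ratner and E. Lindenstrauss show that, for some limit of $f$, one factor is close to an isometry of $\Hy^2$. Ratner's theorems were used in quasi-isometric rigidity by Eskin \cite{E}, for a map already known to be an isometry.

\medskip\noindent
{\bf Step 5 (Isolation).} The limit found in Step 4 is close to a commensurator. A map which is close to a commensurator on a large enough ball is close to it everywhere, so the conclusion passes back to $f$.

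\section{Preliminary material}

\subsection{Rank one spaces}\label{sec:rankone}

Let $v$ be a place of a number field and put $G_v=SL_2(F_v)/\{\pm1\}$. If $v$ is real, let $X_v=\Hy^2$. If $v$ is complex, let $X_v$ be $\Hy^3$ with all distances doubled. If $v$ is finite with residue field of order $q$, let $X_v$ be the Bruhat--Tits tree with edges of length $\log q$. Each $X_v$ has its usual basepoint $o_v$ and boundary $\PP(F_v)$. Products carry the sum metric.

Write $(\cdot|\cdot)_x$ for the Gromov product and $\vis_x$ for the visual probability measure at $x$. A {\em random ray} from $x$ is one whose endpoint has law $\vis_x$. Our normalization gives
\begin{equation}\label{eq:shadow}
\vis_x\{\eta:(\xi|\eta)_x\ge t\}\asymp e^{-t}\qquad(t\ge0).
\end{equation}
A point $x$ is a {\em $C$-center} of three boundary points if their pairwise Gromov products at $x$ are at most $C$. The distance between two $C$-centers of one triple is bounded in terms of $C$.

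A Lipschitz map from a subset of any metric space to $X_v$ extends to the whole space, with the constant multiplied by a bounded factor. This is classical for trees and is proved in \cite{LPS} for hyperbolic spaces.

\begin{lemma}\label{lem:path}
Let $(p_n)_{n\in\Z}$ be points of $X_v$ with $d(p_n,p_{n+1})\le L$. Suppose that $\epsilon>0$ and
$$d(p_{-k},p_n)\ge\epsilon(k+n)-M\qquad\text{for all }k,n\ge0.$$
Then $p_n$ converges to boundary points $p_\pm$ as $n\to\pm\infty$. There is $C=C(L,\epsilon,M)$ with $(p_{\pm n}|p_\pm)_{p_0}\ge\epsilon n-C$ for $n\ge0$, and $(p_+|p_-)_{p_0}\le C$.
\end{lemma}

\begin{proof}
We have $(p_n|p_{n+1})_{p_0}\ge\epsilon n-M-L$ for $n\ge0$. Summing a geometric series in a visual metric gives convergence and the first estimate. The same applies to negative indices.

Suppose $0\le t=\epsilon n-C\le(p_+|p_-)_{p_0}$. The point at distance $t$ from $p_0$ toward $p_+$ is within $O(1)$ of both $[p_0,p_n]$ and $[p_0,p_{-n}]$. By hyperbolicity it is within $O(\log n)$ of points $p_k$ and $p_{-l}$ with $0\le k,l\le n$. The hypothesis gives $k+l=O(\log n)$, and hence $t=O(\log n)$. This bounds $n$.
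\end{proof}

\subsection{Thin maps of rank one spaces}

An $L$-Lipschitz map $h$ between two of the spaces $X_v$ is {\em $(L,C,\alpha)$-thin}, where $\alpha<1$, if for all open balls
$$\operatorname{vol}\bigl(h^{-1}(B(x',1))\cap B(x,r)\bigr)\le Ce^{\alpha r}.$$
This class is closed under locally uniform limits and under composition with isometries. For such $h$, the set $h^{-1}(B(x',\rho))\cap B(x,r)$ is covered by $\exp(\alpha r+O(1+\rho))$ unit balls.

\begin{lemma}\label{lem:center}
Let $h$ be $(L,C,\alpha)$-thin.
\begin{enumerate}
\item For almost every $\xi$, the map $h$ has a limit $\partial h(\xi)$ along rays to $\xi$. There is $C_1=C_1(L,C,\alpha)$ such that, for every $x$, the point $h(x)$ is a $C_1$-center of $(\partial h(\xi_i))_{i=1}^3$ with $\vis_x^3$-probability at least $2/3$.
\item The image of $h$ contains the vertex set of a quasi-isometrically embedded trivalent tree.
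\end{enumerate}
\end{lemma}

\begin{proof}
Take independent random rays $r,r'$ from $x$, and integers $n\ge k\ge0$. By \eqref{eq:shadow}, $r'(n)$ lies in a given unit ball with probability $O(e^{-n})$. Conditioning on $r$, we find that $d(h(r(k)),h(r'(n)))\le\epsilon(k+n)$ has probability at most $\exp((\alpha-1)n+O(1+\epsilon n))$. For small $\epsilon$ this is summable over $k\le n$. By symmetry, the hypothesis of Lemma \ref{lem:path} holds for the images of $r,r'$ with probability tending to $1$ as $M\to\infty$, uniformly in $x$. This proves (1).

Fix a large $n$. By Lemma \ref{lem:path}, every point of the image sees three other points of the image, at distances in $[\epsilon n-O(1),Ln]$, with pairwise Gromov products $O(1)$. These error terms do not depend on $n$. Build a tree recursively, discarding at each new vertex the one of these three points whose Gromov product with the parent is largest. The edges are long and the Gromov products at the vertices are bounded, so the tree is quasi-isometrically embedded.
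\end{proof}

\subsection{Three rigidity theorems}

The first is a special case of Proposition 4.8 of \cite{Bw}.

\begin{theorem}[\cite{Bw}]\label{thm:bowditch}
Let $Z_1,\dots,Z_s$ be complete $\R$-trees in which every point has valence at least three. A bilipschitz embedding of $\prod Z_i$ into a product of $s'\le s$ complete $\R$-trees preserves coordinatewise medians.
\end{theorem}

It follows that $s'=s$ and that the embedding is a product map, up to a permutation of the factors. Indeed, a half-tree in one target factor pulls back to a median convex set with convex complement. Such a set, if proper and nonempty, comes from a single $Z_i$. Two such sets coming from different $Z_i$ cross, while two half-trees of one tree do not. So each target coordinate depends on only one source coordinate. By injectivity every source coordinate is used.

Put $G=\prod_{v\in S}G_v$. Then $\Gamma$ is a lattice in $G$. By strong approximation and the Howe--Moore theorem, each $G_v$ acts on $\Gamma\backslash G$ in a mixing way.

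\begin{theorem}[\cite{Ra}]\label{thm:ratner}
Consider the quotient of a connected Lie group by a lattice. A probability measure on it which is invariant and ergodic under a one-parameter unipotent group is the invariant measure on a closed orbit of a closed connected subgroup containing that group.
\end{theorem}

The next result is a special case of Theorem 1.1 of \cite{L}. Invariance under $b'$ supplies the recurrence hypothesis made there.

\begin{theorem}[\cite{L}]\label{thm:lind}
Let $G_1'=PSL_2(\R)$ and $G_2'$ be distinct factors of $G'$. Let $a'(t)$ be the diagonal group of $G_1'$ and let $b'\in G_2'$ be hyperbolic. Suppose that a probability measure on $\Gamma'\backslash G'$ is invariant under $a'(t)$ and $b'$, and that almost all of its $a'(t)$-ergodic components have positive entropy. Then it is $G_1'$-invariant.
\end{theorem}

\section{The geometry of $\Gamma$}

\subsection{The depth function}

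We regard $X=\prod_{v\in S}X_v$ as a subset of the restricted product $\mathbb X$ of all the $X_v$, by taking the coordinates outside $S$ to be $o_v$.

Normalize absolute values so that the product formula holds. On $F_v^2$ let $\|\cdot\|_v$ be the Euclidean norm, the square of the Hermitian norm, or the maximum norm, according as $v$ is real, complex or finite. For $0\ne w\in F_v^2$ and $g\in GL_2(F_v)$ put
$$\beta_w^v(go_v)=-\log\bigl(|\det g|_v\,\|g^{-1}w\|_v^2\bigr),$$
and extend linearly over edges. This is a Busemann function which increases at unit speed toward $[w]$.

A {\em cusp} is a point $\xi=[w]\in\PP(F)$. For $x\in\mathbb X$ define
$$D_\xi(x)=\sum_v\beta_w^v(x_v),\qquad D(x)=\max\Bigl(0,\sup_\xi D_\xi(x)\Bigr).$$
By the product formula, $D_\xi$ does not depend on the choice of $w$, and $D_{g\xi}(gx)=D_\xi(x)$ for $g\in PGL_2(F)$. Hadamard's inequality gives $\beta_w^v+\beta_{w'}^v\le-2\log|\det(w,w')|_v$. Summing over $v$, we obtain
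\begin{equation}\label{eq:disjoint}
D_\xi+D_\eta\le0\qquad(\xi\ne\eta).
\end{equation}
So the horoballs $\{D_\xi>0\}$ are disjoint, and $D_\xi(x)=0$ implies $D(x)=0$.

Let $\Omega=\{x\in X:D(x)=0\}$. It contains $o$. The function $D$ is $1$-Lipschitz, and we can reach $\Omega$ from $x$ by moving any one chosen coordinate a distance $D(x)$. By reduction theory (see \cite{Bo}), $\Gamma$ acts cocompactly on $\Omega$, and $\Gamma g\mapsto D(go)$ is a proper integrable function on $\Gamma\backslash G$. In particular $d(x,\Gamma o)=D(x)+O(1)$. A commensurator changes $D$ on $X$ by a bounded amount.

\subsection{Random points}

The next estimate is a form of Sullivan's disjoint spheres argument \cite{Su}.

\begin{lemma}\label{lem:shallow}
Let $x\in X$, $v\in S$ and $t\ge0$. Obtain $x^t$ by moving $x_v$ a distance $t$ along a random ray. Then for $\Delta\ge0$,
$$\Pr\bigl(D(x^t)>\max(0,D(x)-t)+\Delta\bigr)=O(e^{-\Delta/2}),$$
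uniformly in $x$ and $t$.
\end{lemma}

\begin{proof}
We may assume $\Delta$ is large. If the ray ends at $\eta$, then
$$D_\xi(x^t)=D_\xi(x)-t+2\min\bigl(t,(\xi|\eta)_{x_v}\bigr)+O(1).$$
Put $u=\max(0,D(x)-t)$, so that $u\ge D_\xi(x)-t$ for all $\xi$. By \eqref{eq:shadow}, the event $D_\xi(x^t)>u+\Delta$ is either empty or has probability $O(e^{-\Delta/2})$ times that of the event $D_\xi(x^t)>u$. The latter events are disjoint by \eqref{eq:disjoint}. Now sum over $\xi$.
\end{proof}

\section{The Splitting Theorem}

\begin{theorem}[Splitting Theorem]\label{thm:split}
Let $s=|S|\ge2$ and $|S'|\le s$, and let $f:\Gamma\to\Gamma'$ be thin and Lipschitz. Then $|S'|=s$. The places can be numbered so that $f$ lies at bounded distance from a product $\Phi=\Phi_1\times\dots\times\Phi_s$ of $(L,C,\alpha)$-thin maps $X_i\to X_i'$, and
\begin{equation}\label{eq:depth}
D'(\Phi(x))\le L\,D(x)+C\qquad(x\in X).
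\end{equation}
All constants depend only on the groups and on the constants of $f$.
\end{theorem}

Identify the groups with their orbits, up to bounded error, and extend $f$ to a Lipschitz map $X\to X'$. A ball of radius $\rho$ in $X'$ contains $e^{O(1+\rho)}$ orbit points. So thinness gives the following count. If $D(x_0)\le\Delta$ and $x'\in X'$, the set
\begin{equation}\label{eq:count}
\{x\in B(x_0,r):D(x)\le\Delta,\ d(f(x),x')\le\rho\}
\end{equation}
is covered by $\exp(\alpha r+O(1+\rho+\Delta))$ unit balls.

\subsection{Random trees}

Let $\cT$ be the rooted metric tree with three upward edges at every point of height $j^2$, $j=0,1,2,\dots$, and no other branching. Its edges correspond to nonempty words $w$ in $\{1,2,3\}$. The edge $w$ spans the heights from $(|w|-1)^2$ to $|w|^2$. Write $|x|$ for the distance to the root in $\cT$ or in $\cT^s$.

The tree $\cT$ has $e^{O(\sqrt n)}$ points of integer height at most $n$. On the other hand, its branch points are sublinearly spaced. So in an asymptotic cone of $\cT$ based at the root, every point has valence at least three.

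Fix $y\in\Omega$. For each $v\in S$, independently, choose boundary points $\xi_w$ of $X_v$ as follows. The points $\xi_1,\xi_2,\xi_3$ are independent with law $\vis_{y_v}$. Given $\xi_w$, the three points $\xi_{wi}$ are independent, with law $\vis_{y_v}$ conditioned on $\{\eta:(\xi_w|\eta)_{y_v}\ge|w|^2\}$. Each of these steps preserves $\vis_{y_v}$.

Send the point of height $t$ on the edge $w$ to the point at distance $t$ from $y_v$ toward $\xi_w$. Taking the product over $v$ gives a random map $\jmath:\cT^s\to X$, coarsely Lipschitz with uniform constants. Each fixed infinite branch of $\cT$ is sent to within bounded distance of a random ray from $y_v$.

\begin{lemma}\label{lem:random}
There is $\epsilon>0$ such that, with probability tending to $1$ as $M\to\infty$, uniformly in $y$, all $x,x'\in\cT^s$ satisfy
\begin{equation}\label{eq:lower}
d(f\jmath(x),f\jmath(x'))\ge\epsilon\,d(x,x')-M(1+|x|+|x'|)^{2/3}.
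\end{equation}
\end{lemma}

\begin{proof}
It suffices to treat points whose coordinates have integer height. Apply Lemma \ref{lem:shallow} to one coordinate at a time and take a union bound. With probability tending to $1$ as $M_1\to\infty$,
\begin{equation}\label{eq:shallow}
D(\jmath(x))\le M_1(1+|x|)^{2/3}\qquad\text{for all }x.
\end{equation}

Fix $x,x'$ and put $n=1+|x|+|x'|$. Let $c_v$ be the last common point of the paths from the root to $x_v$ and to $x_v'$. By symmetry we may assume that $r=d(c,x')\ge d(x,x')/2$. Condition on the $\xi_w$ for the edges leading to $x$, in every coordinate. This determines $\jmath(x)$ and $\jmath(c)$.

Either $d(c_v,x_v')=O(\sqrt n)$, or the path to $x_v'$ has a first unconditioned edge, which starts at height at most $|c_v|+O(\sqrt n)$. By \eqref{eq:shadow}, the boundary point attached to that edge has density at most $e^{|c_v|+O(\sqrt n)}$ with respect to $\vis_{y_v}$. The later steps preserve this bound. Hence $\jmath(x')$ lies in a given unit ball with conditional probability at most $e^{-r+O(\sqrt n)}$. It also lies within $r+O(\sqrt n)$ of $\jmath(c)$.

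By the count for \eqref{eq:count}, the probability that \eqref{eq:shallow} holds and $d(f\jmath(x),f\jmath(x'))\le2\epsilon r$ is at most
$$\exp\bigl((\alpha-1)r+O(\epsilon r+M_1n^{2/3})\bigr).$$
Choose $\epsilon$ so that the total coefficient of $r$ is negative. Failure of \eqref{eq:lower} requires $2\epsilon r>Mn^{2/3}$, and there are $e^{O(\sqrt n)}$ pairs for each $n$. So for fixed $M_1$ the sum over all pairs tends to $0$ as $M\to\infty$.
\end{proof}

\begin{lemma}\label{lem:sublinear}
If \eqref{eq:lower} holds, then $|S'|=s$ and there is a bijection $\pi:S\to S'$ such that
$$d\bigl(f\jmath(x)_{\pi v},f\jmath(x')_{\pi v}\bigr)\le\theta(n)\qquad\text{whenever }x_v=x_v'\text{ and }|x|,|x'|\le n.$$
Here $\theta(n)=o(n)$, and $\theta$ depends only on $M$ and the constants of $f$.
\end{lemma}

\begin{proof}
Fix $\delta>0$. We claim that for $n\ge n(\delta)$ some bijection $\pi_n$ gives the bound $\delta n$. Otherwise take counterexamples with $n\to\infty$, rescale by $n$, and pass to an ultralimit. By \eqref{eq:lower} we get a bilipschitz embedding of a product of $s$ cones of $\cT$ into a product of $|S'|$ real trees. It is not a product map for any bijection, contrary to Theorem \ref{thm:bowditch}.

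Suppose two bijections give such a bound, at radius $n$ or $n+1$, and differ at $v$. Moving the $v$-coordinate a distance $n$ from the root then moves every target coordinate by at most $\delta(n+1)$. For small $\delta$ and large $n$ this contradicts \eqref{eq:lower}. So $\pi_n$ is unique, and is constant from a uniformly bounded $n$ onward.
\end{proof}

\subsection{Proof of the Splitting Theorem}

{\it The bijection is not random.} Consider a ray in $X$ which moves only in the factor $X_v$, toward $\xi$. Let $\pi_v(\xi)$ be the set of target coordinates in which the image of this ray under $f$ fails to move sublinearly. Since $f$ is Lipschitz, this set does not depend on the starting point.

By Lemmas \ref{lem:random} and \ref{lem:sublinear}, for almost every $(\xi_v)_{v\in S}$ the sets $\pi_v(\xi_v)$ are singletons which form a bijection $S\to S'$. Any $s-1$ values of a bijection determine the last. By Fubini's theorem each $\pi_v$ is almost everywhere constant. So $\pi$ is almost surely a fixed bijection, independent of $y$.

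\medskip\noindent
{\it The product structure.} Let $y,\tilde y\in\Omega$ satisfy $y_v=\tilde y_v$. Use the same random tree in $X_v$ for both points. For a uniform $M$, some outcome satisfies \eqref{eq:lower} for both.

Take three branches of this tree which diverge at the root, keep the other coordinates equal to those of $y$, and look at the $\pi v$-coordinate of $f$. By \eqref{eq:lower} and Lemma \ref{lem:sublinear}, each pair of branches satisfies the hypothesis of Lemma \ref{lem:path} with uniform constants. So $f(y)_{\pi v}$ is a $C$-center of the three limit points.

The paths obtained from $\tilde y$ stay at finite distance from those obtained from $y$, so they have the same limits. Thus $f(\tilde y)_{\pi v}$ is a $C$-center of the same triple. It follows that $d(f(y)_{\pi v},f(\tilde y)_{\pi v})$ is uniformly bounded.

For $x\in X_v$ choose $y\in\Omega$ with $y_v=x$, and put $\Phi_v(x)=f(y)_{\pi v}$. If $d(x,\tilde x)\le1$, there is a point of $\Omega$ over $\tilde x$ within distance $2$ of $y$. So $\Phi_v$ is coarsely Lipschitz. We make it Lipschitz by restricting to a net and extending. The product $\Phi$ is at bounded distance from $f$ on $\Omega$, and \eqref{eq:depth} follows.

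\medskip\noindent
{\it The factors are thin.} Let $x_1,\dots,x_k\in B(x_0,r)\subset X_v$ be $1$-separated points whose images lie in a unit ball. Choose the remaining coordinates $z$ by going far along a random ray in one other factor. By Lemma \ref{lem:shallow}, for a uniform $\Delta$ each event $D(x_i,z)\le\Delta$ has probability at least $9/10$. So some $z$ works for $x_0$ and for at least half of the other $x_i$. The $f$-images of these points $(x_i,z)$, $i\ge1$, lie in a ball of bounded radius. The count for \eqref{eq:count} gives $k=O(e^{\alpha r})$. \qed

\section{Action Rigidity}

From now on $|S|=|S'|=s\ge2$, and the first place of $S'$ is real. Thus $X_1'=\Hy^2$ and $G_1'=PSL_2(\R)$. A subscript $*$ refers to the product of the factors $2,\dots,s$.

Fix $L,C,\alpha$. Let $\cF_i$ be the space of $(L,C,\alpha)$-thin maps $X_i\to X_i'$, with the topology of locally uniform convergence. Let $\cA\subset\prod\cF_i$ be the closed set of product maps satisfying \eqref{eq:depth}. It is invariant under $\psi\mapsto\gamma'\psi\gamma^{-1}$ for $\gamma\in\Gamma$ and $\gamma'\in\Gamma'$. By the Arzel\`a--Ascoli theorem, $\Gamma'\backslash\cA$ is compact.

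\begin{theorem}[Action Rigidity]\label{thm:action}
Let $\Phi\in\cA$, and let $\cY$ be the closure of $\Gamma'\Phi\Gamma$. Then $[F:\Q]=[F':\Q]$, the first place of $S$ is real, and some $\psi\in\cY$ has $\psi_1$ at bounded distance from an isometry of $\Hy^2$.
\end{theorem}

Let $a\in G_1$ be a diagonal element translating toward $\infty$. Let $a'(t)\in G_1'$ be the diagonal element translating by $t$ toward $\infty$. Let $U\subset G_1$ and $U'\subset G_1'$ be the unipotent groups fixing $\infty$. Fix hyperbolic diagonal elements $b\in G_2$ and $b'\in G_2'$.

\subsection{Two consequences of measure rigidity}

The passage from topological entropy to measure rigidity in the next proof follows \cite{EKL}.

\begin{lemma}\label{lem:unbounded}
If $\psi\in\prod\cF_i$, then $D'$ is unbounded on $\psi(X)$.
\end{lemma}

\begin{proof}
Suppose not. For large $R$ consider the compact invariant set
$$\cK=\{\Gamma'g':D'(g'a'(t)b'^no')\le R\ \text{ for all }t\in\R,\ n\in\Z\}.$$
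By Lemma \ref{lem:center}, $\psi_1(X_1)$ contains a quasi-isometrically embedded trivalent tree, and some geodesic lies in a bounded neighborhood of $\psi_2(X_2)$. So there is $g_*'$ such that $\Gamma'(g_1',g_*')\in\cK$ whenever $g_1'0$ and $g_1'\infty$ are ends of that tree.

For some $\kappa>0$ and all large $t$, there are $e^{\kappa t}$ such $g_1'$ which lie in a fixed bounded set and are pairwise far apart at time $t$. A fixed proportion of them start much closer together than the injectivity radius on $\cK$. Any two of these orbits become a definite distance apart in $\cK$ before time $t$. So $a'(t)$ has positive topological entropy on $\cK$, and some invariant measure on $\cK$ has positive entropy.

Two points of $\cK$ which stay close for all time differ by an element of the centralizer of $a'(t)$. So the flow is entropy-expansive, and entropy is upper semicontinuous in the measure \cite{Bn}. Averaging over powers of $b'$ therefore gives a measure of positive entropy which is also $b'$-invariant. Discard its $a'(t)$-ergodic components of zero entropy; they form a $b'$-invariant set.

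By Theorem \ref{thm:lind}, $\cK$ contains a $G_1'$-orbit. But $D'$ is unbounded on every slice $\Hy^2\times\{z\}$, a contradiction.
\end{proof}

Let $G_\infty$ be the product of the archimedean factors of $G$. By strong approximation, the quotient of $\Gamma\backslash G$ by the stabilizers of the $o_v$ at the finite places is $Y=PSL_2(\mathcal O_F)\backslash G_\infty$. Define $Y'$ in the same way.

\begin{lemma}\label{lem:haar}
Let $1\ne u'\in U'$, and let $\nu'$ be a $u'$-invariant ergodic probability measure on $Y'$. If $g_1'\infty$ is $\nu'$-almost never a cusp, then $\nu'$ is Haar measure.
\end{lemma}

\begin{proof}
Haar measure is $u'$-ergodic, so it suffices to prove the claim for $\int_0^1\nu'u'^t\,dt$. By Theorem \ref{thm:ratner}, this measure is carried by the image of a coset $Jg'$. Here $J$ is closed and connected, it contains $g'u'^tg'^{-1}$, and it meets $PSL_2(\mathcal O_{F'})$ in a lattice $\Sigma$. We may choose $g'$ so that $g_1'\infty$ is not a cusp.

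Take the Zariski closure of $\Sigma$ after restricting scalars to $\Q$, and let $\mathfrak h\subset\mathfrak{sl}_2(F')$ be its Lie algebra over $\Q$. By the Borel density theorem \cite[\S4.7]{Mo}, $\mathfrak h\otimes\R$ contains the nilpotent element $N=\operatorname{Ad}(g')\log u'$.

This element is supported at one real place, so $\R N$ is stable under multiplication by $F'$. Hence $N$ lies in the real span of the $F'$-subalgebra $\mathfrak h_0=\bigcap_{c\in F'^\times}c\,\mathfrak h$. If $\mathfrak h_0$ were proper, it would be a nilpotent line or a Borel subalgebra, and $g_1'\infty$ would be a cusp.

So $\Sigma$ is Zariski dense. Then $J$ is normal and contains $G_1'$. Since $G_1'$-orbits are dense in $Y'$, the measure is Haar.
\end{proof}

\subsection{A measure on the space of limits}

Let $\cW$ be the quotient of $G\times\cY$ by the action $(\gamma,\gamma')(g,\psi)=(\gamma g,\gamma'\psi\gamma^{-1})$. The group $G$ acts on $\cW$ by right multiplication on $g$, and the projection $\cW\to\Gamma\backslash G$ is proper and onto. So the probability measures on $\cW$ which project to Haar measure form a nonempty compact convex set. By amenability one of them, $\mu$, is invariant under $U$, $a$ and $b$. Write $T$ for the action of $a$.

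For a pair $(g,\psi)$ put $p_n=\psi_1(g_1a^no_1)$. If $u$ is uniform in the unit ball of $U$, then $uo_1$ stays bounded. The point $ua^{-n}o_1$ is at distance $n\ell+O(1)$ from $o_1$, where $\ell$ is the translation length of $a$, and it lies in a given unit ball with probability $O(e^{-n\ell})$. Since $\psi_1$ is thin and $\mu$ is $U$-invariant, there are $\epsilon,\kappa>0$ with
$$\mu\{d(p_{-n},p_0)\le\epsilon n\}=O(e^{-\kappa n}).$$
By $T$-invariance and the Borel--Cantelli lemma, the hypothesis of Lemma \ref{lem:path} holds almost surely for some $M$. So there are distinct limits $p_\pm$.

Let $g'\in G_1'$ be the unique element which sends $0$ to $p_-$, sends $\infty$ to $p_+$, and sends $o_1'$ to the projection of $p_0$ on the geodesic $(p_-,p_+)$. Almost every point of $\cW$ is determined by three coordinates:
\begin{align*}
z&=\Gamma g\in\Gamma\backslash G,\\
\zeta&=\Gamma'(g',\chi)\in\cN:=\Gamma'\backslash(G_1'\times\cF_*),\qquad\text{where }\chi=\psi_*g_*,\\
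h&=g'^{-1}\psi_1g_1\in\cF_1.
\end{align*}
The group $G_1'$ acts on $\cN$ on the right through $g'$, and $b$ acts through $\chi$. In these coordinates $b$ sends $(z,\zeta,h)$ to $(zb,\zeta b,h)$, and
$$T^n(z,\zeta,h)=\bigl(za^n,\ \zeta a'(\tau_n),\ a'(-\tau_n)ha^n\bigr).$$
The numbers $\tau_n$ depend only on $h$ and tend to $+\infty$. Inequality \eqref{eq:depth} becomes the closed condition
\begin{equation}\label{eq:framed}
D'\bigl(g'h(x_1),\chi(x_*)\bigr)\le L\,D(gx)+C\qquad(x\in X).
\end{equation}
Almost surely $g'\infty$ is not a cusp. Otherwise $D'(g'o_1',\chi(o_*))$ would tend to infinity along the $T$-orbit, contrary to Poincar\'e recurrence.

Let $\cE$ be the $\sigma$-algebra of $b$-invariant sets. It is $T$-invariant, and $h$ is $\cE$-measurable. Since $b$ is ergodic on $\Gamma\backslash G$, the coordinate $z$ is independent of $\cE$. For $w\in\cW$, let $\lambda_w$ be the law of $(z,\zeta)$ under the $b$-ergodic component of $w$. Its first marginal is almost surely Haar measure.

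\subsection{The Twisting Lemma}

The {\em twist} by $(u,u')\in U\times U'$ is the map $(z,\zeta)\mapsto(zu,\zeta u')$. It commutes with $b$.

\begin{lemma}[Twisting Lemma]\label{lem:twist}
Every conull subset of $\cW$ contains a point $w$ such that $\lambda_w$ is invariant under the twist by some $(u,u')\ne(1,1)$.
\end{lemma}

\begin{proof}
We construct an asymptotic pair by the Rokhlin--Sinai method, as in \cite{BHR}.

Choose a Borel lift $(g,\psi)$ of each $w$ such that $d(o,go)$ and $d(o',\psi(go))$ are $O(1+D(go))$. An element $(\gamma(w),\gamma'(w))$ carries $(ga,\psi)$ to the lift of $Tw$. Its length is $O(1+D(go))$, which is integrable. So the partition of $\cW$ by its value has finite entropy.

Choose partitions $\cP_1\le\cP_2\le\cdots$ of finite entropy which refine this one, with two further properties. First, $\cP_1$ refines a finite partition in the coordinate $z$ which has positive entropy under $a$. Second, for a fixed metric and a compact exhaustion of the space of triples $(g,g',\chi)$, every cell of $\cP_k$ whose lift meets the $k$th compact set has a lift of diameter at most $1/k$.

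Write $\cP^+=\bigvee_{n\ge1}T^{-n}\cP$. Since $z$ is independent of $\cE$, the relative entropy $H_0=H(\cP_1\mid\cP_1^+\vee\cE)$ is positive. For partitions $\cP,\cQ$ of finite entropy, Pinsker's formula gives
$$H(\cQ\mid\cQ^+\vee T^{-n}\cP^+\vee\cE)\longrightarrow H(\cQ\mid\cQ^+\vee\cE).$$
See \cite[\S7]{Ro}; conditioning on an invariant $\sigma$-algebra does not affect the proof.

Put $\cQ_1=\cP_1$ and $\cQ_k=\cQ_{k-1}\vee T^{-n_k}\cP_k$. We choose $n_k$ so large that the mutual information of $\cQ_{k-1}$ and $T^{-n_k}\cP_k^+$, given $\cQ_{k-1}^+\vee\cE$, is at most $2^{-k}H_0$. The same bound holds with $\cP_1$ as the first argument. Hence the $\sigma$-algebra $\mathcal B=\cE\vee\bigvee_k\cQ_k^+$ satisfies
$$H(\cP_1\mid\mathcal B)\ge H_0/2>0.$$

Shrink the given conull set so that it is $T$-invariant and each of its points $w$ has two properties. The pair $(z,\zeta)$ is $b$-generic for $\lambda_w$, and the lifted forward $T$-orbit returns infinitely often to a compact set. By the last display, this set contains two distinct points in one atom of $\mathcal B$.

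Apply $T$ to them, and call the results $w$ and $\tilde w$. They have the same $h$, and $\lambda_w=\lambda_{\tilde w}$. For all $n\ge0$, the points $T^nw$ and $T^n\tilde w$ have the same value of $(\gamma,\gamma')$. For $n\ge n_k$ they lie in the same cell of $\cP_k$.

So along the return times of $w$, the lifts of $T^nw$ and $T^n\tilde w$ approach each other. Let $(g,g',\chi)$ and $(\tilde g,\tilde g',\tilde\chi)$ be the lifts of $w$ and $\tilde w$. Along these times,
$$a^{-n}g^{-1}\tilde g\,a^n\to1,\qquad a'(-\tau_n)\,g'^{-1}\tilde g'\,a'(\tau_n)\to1.$$
Thus $u=g^{-1}\tilde g\in U$ and $u'=g'^{-1}\tilde g'\in U'$. Also $\chi=\tilde\chi$, because the numbers $d(\chi(x),\tilde\chi(x))$ are unchanged when one element of $\Gamma'$ is applied to both maps.

Since $w\ne\tilde w$, we have $(u,u')\ne(1,1)$. The twist by $(u,u')$ is a homeomorphism commuting with $b$, and it takes one generic point of $\lambda_w$ to another. Therefore it preserves $\lambda_w$.
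\end{proof}

\subsection{Proof of the Action Rigidity Theorem}

Let $V_w$ be the group of $u\in U$ such that the twist by $(u,1)$ preserves $\lambda_w$. Then $V_{Tw}=a^{-1}V_wa$. By Poincar\'e recurrence, applied to its diameter, $V_w$ is almost surely trivial or unbounded.

Use Lemma \ref{lem:twist} to choose $w$ and $(u,u')$ so that this dichotomy holds and $\lambda=\lambda_w$ has the almost sure properties found above. That is, its first marginal is Haar, its support satisfies \eqref{eq:framed} for the map $h$ of $w$, and $g'\infty$ is $\lambda$-almost never a cusp.

\medskip\noindent
{\bf Case 1.} Suppose $u'=1$. Then $V_w$ contains a sequence $u_k\to\infty$. For bounded functions $\varphi$ of $z$ and $\varphi'$ of $\zeta$, mixing gives
$$\int\varphi(z)\varphi'(\zeta)\,d\lambda=\int\varphi(zu_k)\,\mathbb E_\lambda(\varphi'\mid z)\,dz\longrightarrow\int\varphi\,d\lambda\int\varphi'\,d\lambda.$$
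So $\lambda$ is a product measure. Hence there is a single $(g',\chi)$ for which \eqref{eq:framed} holds for every $g\in G$. Given $x$, choose $g$ with $gx$ near $o$. We find that $D'$ is bounded on the image of $g'h\times\chi$. This contradicts Lemma \ref{lem:unbounded}.

\medskip
So $u'\ne1$. Replace $\chi$ by an element $g_*'\in G_*'$, chosen according to Haar measure among those which move $o_*'$ to within a fixed large distance of $\chi(o_*)$. This turns $\lambda$ into a $(u,u')$-invariant measure on $\Gamma\backslash G\times\Gamma'\backslash G'$. Every point $(\Gamma g,\Gamma'g')$ of its support satisfies
\begin{equation}\label{eq:support}
D'\bigl(g'(h(x),o_*')\bigr)\le L\,D\bigl(g(x,o_*)\bigr)+C'\qquad(x\in X_1).
\end{equation}
In particular, $\Gamma'g'$ stays bounded when $\Gamma g$ does. Let $\nu$ be a typical ergodic component for $(u,u')$. By Lemma \ref{lem:haar}, it projects to Haar measure on $Y'$.

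\medskip\noindent
{\bf Case 2.} Suppose $u=1$, or the first place of $S$ is finite. Then $u$ generates a relatively compact group, so the first marginal of $\nu$ has compact support. The second marginal then has compact support too. This is impossible, since $Y'$ is not compact.

\medskip\noindent
{\bf Case 3.} Suppose $u\ne1$ and the first place of $S$ is archimedean. Project $\nu$ to $Y\times Y'$. Both marginals are Haar, since $u$ is ergodic. By Theorem \ref{thm:ratner}, $\bar\nu=\int_0^1\nu\,(u^t,u'^t)\,dt$ is the invariant measure on an orbit of a connected group $J\subset G_\infty\times G_\infty'$. This group projects onto both $G_\infty$ and $G_\infty'$.

If $J$ contained a simple factor of either group, ergodicity of that factor would make $\bar\nu$ the product measure. That is excluded by the boundedness noted after \eqref{eq:support}. So $J$ is the graph of an isomorphism $G_\infty\to G_\infty'$. Comparing dimensions gives $[F:\Q]=[F':\Q]$.

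Since $J$ contains $(u,u')$, the isomorphism takes $G_1$ to $G_1'$. So the first place of $S$ is real, and on $G_1$ the isomorphism is conjugation by an isometry $\iota:X_1\to X_1'$. The $J$-orbit is a finite cover of $Y$, so $(u,u')$ is ergodic on it. Hence $\nu=\bar\nu$.

It follows that, for some fixed $g$ and $g'$, inequality \eqref{eq:support} holds at all the points $(gk,\,g'\iota k\iota^{-1})$ with $k\in G_1$. Given $x\in X_1$, choose $k$ so that $kx=o_1$ and so that $g_1'\iota k\iota^{-1}h(x)$ lies on the ray from $g_1'\iota(o_1)$ to the cusp $\infty$. The right side of \eqref{eq:support} is then independent of $x$. The left side is at least $d(\iota(x),h(x))-O(1)$.

So $h$ is at bounded distance from $\iota$. The map $\psi\in\cY$ in a lift of $w$ has $\psi_1$ equal to $h$ up to isometries, and the theorem follows. \qed

\section{Theorems A, B and C}

\subsection{From one factor to all factors}

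\begin{lemma}\label{lem:onefactor}
Suppose that $[F:\Q]=[F':\Q]$, that $\psi\in\cA$, and that $\psi_1$ is at bounded distance from an isometry of $\Hy^2$. Then $\psi$ is at bounded distance from a commensurator.

If $F=F'$, the first places agree, and $\psi_1$ is within $\delta$ of the identity, then $\psi$ is within $C+2\delta$ of the identity.
\end{lemma}

\begin{proof}
Embed $F$ and $F'$ in $\R$ by their first places, and let $c\in PGL_2(\R)$ be the isometry. Let $\xi'\in\PP(F')$. Along the ray in $X_1\times\{o_*\}$ toward $c^{-1}\xi'$, the function $D'\circ\psi$ tends to infinity. By \eqref{eq:depth} so does $D$. The ray therefore ends in a single horoball, and $c^{-1}\xi'$ is a cusp.

Thus $c^{-1}\PP(F')\subset\PP(F)$. Taking cross ratios gives $F'\subset F$. So $F'=F$ and $c\in PGL_2(F)$. After composing $\psi$ with $c^{-1}$ and enlarging $C$, we are in the situation of the second assertion.

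Now $X$ and $X'$ lie in the same space $\mathbb X$. Let $y\in X_*$ and $y'=\psi_*(y)$. For a cusp $\xi=[w]$, choose $x\in X_1$ with $D_\xi(x,y)=0$. Then $D(x,y)=0$, so $D_\xi(x,y')\le C+\delta$. Subtracting gives
$$\sum_{v\ne1}\bigl(\beta_w^v(y_v')-\beta_w^v(y_v)\bigr)\le C+\delta.$$
Only places in $S\cup S'$ contribute. By weak approximation, the supremum of the left side over all cusps is $d(y,y')$.

So $\psi$ moves points of $X\subset\mathbb X$ by at most $C+2\delta$. This forces $S\subset S'$, and hence $S=S'$.
\end{proof}

\subsection{The Isolation Lemma}

\begin{lemma}[Isolation Lemma]\label{lem:isolation}
Let $\psi\in\cA$ be at bounded distance from a commensurator $c$. Then all maps in some neighborhood of $\psi$ in $\cA$ lie within a common bounded distance of $c$.
\end{lemma}

\begin{proof}
Compose with $c^{-1}$ and enlarge $C$. We may then assume that $X'=X$ and that $\psi$ is within $\delta$ of the identity. Put $\rho=C+\delta+3$.

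Let $y\in X$ have $D(y)\le1$, and let $\tilde x\in X_1$ be at distance $\rho$ from $y_1$. Since cusps are dense in $\partial X_1$, some cusp $\xi$ satisfies
\begin{equation}\label{eq:gain}
D_\xi(\tilde x,y_*)-D_\xi(y)>\rho-1.
\end{equation}
This is an open condition, and $\Gamma$ acts cocompactly on the set of such pairs $(y,\tilde x)$. So we can always choose $\xi$ with $|D_\xi(y)|\le R$, for a uniform $R$.

Let $\Phi\in\cA$ be within distance $1$ of $\psi$ on the closed ball of radius $R$ about $o$. Consider $\Omega_1=\{x\in X_1:D(x,o_*)\le1\}$. It is the complement in $\Hy^2$ of a family of open horodisks with disjoint closures. It is connected and contains $o_1$.

Suppose some $x\in\Omega_1$ has $d(x,\Phi_1(x))=\rho$. Choose $\xi$ as above for $y=(x,o_*)$ and $\tilde x=\Phi_1(x)$. There is $z\in X_*$ within $R$ of $o_*$ with $D_\xi(x,z)=0$. The difference in \eqref{eq:gain} does not depend on the $X_*$-coordinate, and $\Phi_*$ moves $z$ by at most $\delta+1$. So
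$$D_\xi(\Phi(x,z))>\rho-1-(\delta+1)>C.$$
Since $D(x,z)=0$, this contradicts \eqref{eq:depth}.

The map $\Phi_1$ moves $o_1$ by less than $\rho$. By connectedness it moves every point of $\Omega_1$ by less than $\rho$. A ray whose endpoint is not a cusp returns to $\Omega_1$ at arbitrarily large times. Hence $\partial\Phi_1$ is the identity almost everywhere.

Apply Lemma \ref{lem:center}(1) to $\Phi_1$ and to the identity map. For every $x\in X_1$, the points $x$ and $\Phi_1(x)$ are $C_1$-centers of a common triple. So $\Phi_1$ is uniformly close to the identity on all of $X_1$. The second assertion of Lemma \ref{lem:onefactor} finishes the proof.
\end{proof}

\subsection{Proof of Theorem A}

By Theorem \ref{thm:split}, $f$ is at bounded distance from some $\Phi\in\cA$. We number the places so that the first place of $S'$ is real. By Theorem \ref{thm:action} and Lemma \ref{lem:onefactor}, some sequence $\gamma_j'\Phi\gamma_j$ converges to a map at bounded distance from a commensurator $c$. By Lemma \ref{lem:isolation}, $\gamma_j'\Phi\gamma_j$ is at bounded distance from $c$ for large $j$. So $f$ is at bounded distance from the commensurator $\gamma_j'^{-1}c\gamma_j^{-1}$.

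This argument applies to every element of $\cA$. By Lemma \ref{lem:isolation} and the compactness of $\Gamma'\backslash\cA$, there are finitely many commensurators $c_i$ such that every element of $\cA$ is uniformly close to some $\gamma'c_i$. There are only finitely many numberings of the places. This gives the uniformity of the constants. \qed

\subsection{Proof of Theorem B}

Clearly (2) implies (1), and (1) implies (3) by Theorem A. If $m$ and $n$ have the same prime divisors, the groups coincide.

Suppose $n$ has more prime divisors than $m$. Choose a subproduct $X_0$ of the space of $\Gamma_n$ consisting of $\Hy^2$ and as many trees as $m$ has prime divisors. Let $T_\ell$ be one of the unused trees. Regular trees of finite valence at least three are all quasi-isometric. So $\Gamma_m$ embeds quasi-isometrically in $X_0$.

For each cusp $\xi$, choose a ray $r_\xi$ from the basepoint of $T_\ell$ which points away from $\xi$. Define $k:X_0\to T_\ell$ by $k(x)=r_\xi(D_\xi(x))$ when $D_\xi(x)>0$, and let $k(x)$ be the basepoint when $D(x)=0$. By \eqref{eq:disjoint}, $k$ is $1$-Lipschitz and $D(x,k(x))=0$ for all $x$. So $x\mapsto(x,k(x))$ is a bilipschitz embedding of $X_0$ into the set $\Omega$ of $\Gamma_n$. This proves (2). \qed

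\subsection{Proof of Theorem C}

Let $i:\Gamma_p\to\Lambda$ be thin and Lipschitz, with $i(1)=1$, and let $r:\Lambda\to\Gamma_p$ be regular. For $\lambda\in\Lambda$, the maps $\gamma\mapsto r(\lambda\,i(\gamma))$ are thin and Lipschitz with uniform constants. By Theorem A they are uniform quasi-isometries. In particular, $i$ is a quasi-isometric embedding.

Composing $\lambda\,i$ with a coarse inverse of this quasi-isometry gives maps $\sigma_\lambda:\Gamma_p\to\lambda\,i(\Gamma_p)$. They are uniformly coarsely Lipschitz. For a uniform $C$, the map $r\sigma_\lambda$ is within $C$ of the identity, and $d(\sigma_\lambda(r(\lambda)),\lambda)\le C$.

Suppose $i$ is not coarsely onto. We claim that for all $k$ and $R$ there are $k$ points of $\Lambda$, pairwise more than $R$ apart, whose images under $r$ lie in a ball of radius $C$. The case $k=1$ is trivial.

For the inductive step, choose $\ell\in\Lambda$ at distance more than $R$ from $i(\Gamma_p)$. Take $\lambda_1,\dots,\lambda_k$ as in the claim, with separation much larger than $R+|\ell|$. Put $\gamma=r(\lambda_k\ell)$. Each $\sigma_{\lambda_j}(\gamma)$ is within $O(1+|\ell|)$ of $\lambda_j$. The point $\lambda_k\ell$ is within $|\ell|$ of $\lambda_k$ and more than $R$ from $\sigma_{\lambda_k}(\gamma)\in\lambda_k\,i(\Gamma_p)$. So the $k+1$ points $\sigma_{\lambda_1}(\gamma),\dots,\sigma_{\lambda_k}(\gamma),\lambda_k\ell$ are pairwise more than $R$ apart, and their images are within $C$ of $\gamma$.

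For large $k$ the claim contradicts the bound on the fibers of $r$. So $i$ is a quasi-isometry. By \cite[Theorem C]{T}, a finitely generated group quasi-isometric to $\Gamma_p$ is, modulo a finite normal subgroup, abstractly commensurable to $\Gamma_p$. \qed

\end{document}
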